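\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\eps{\varepsilon}
\def\p{\partial}
\def\LL{{\mathfrak L}}
\def\dist{\operatorname{dist}}
\def\supp{\operatorname{supp}}

\begin{document}

\title[Complex vector fields and Diophantine inequalities]
{Sums of squares of complex vector fields \\ and Diophantine inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

To finitely many vector fields $Z_j$ with smooth complex coefficients in an open set $U\subset\R^n$ are associated an operator and a quadratic form,
\[
\LL=\sum_j Z_j^*Z_j,\qquad Q(u)=\sum_j\|Z_ju\|^2 .
\]
Adjoints and unlabelled norms are those of $L^2$ with Lebesgue measure. The operator is \emph{hypoelliptic} in $U$ if a distribution $u$ is smooth in every open subset of $U$ in which $\LL u$ is smooth. The system $\{Z_j\}$ is \emph{subelliptic with gain} $\eps>0$ at a point if that point has a neighborhood $V$ such that
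\begin{equation}\label{sub}
\|u\|_{H^\eps}^2\le C\big(Q(u)+\|u\|^2\big)\qquad\text{for all }u\in C_0^\infty(V).
\end{equation}
This implies hypoellipticity in $V$. The system has \emph{step} $\le r$ at a point if its commutators with at most $r$ factors span the complexified tangent space there.

For real fields, H\"ormander's bracket condition \cite{Ho}, that the step be finite, is equivalent to subellipticity. Siu asked whether it remains sufficient for complex fields; see \cite{Siu}, \cite{Kohn}. Kohn \cite{Kohn} proved that step $\le2$ gives \eqref{sub} with $\eps=\frac12$, and that subellipticity can fail from step $3$ on. His counterexamples are still hypoelliptic. Christ \cite{Ch} added a variable and obtained examples which are not.

There remains the problem of finding the condition which should replace H\"ormander's. Kohn \cite[\S1]{Kohn} expected that subelliptic multipliers would make it possible to treat general complex fields. Since then, sufficient conditions for subellipticity have been found by Altomani, Hill, Nacinovich and Porten \cite{AHNP}, and Kohn's step two theorem has been extended by Parmeggiani \cite{Pa}. Families of models have been analyzed in \cite{BDKT}, \cite{BMT}, \cite{KPZ}, and integrable systems of tube type in \cite{Ma}, \cite{JT}, \cite{DH}. No general characterization has emerged.

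We show that there is no characterization of an algebraic or of an algorithmic kind, either of subellipticity or of hypoellipticity. This is so already at step $3$, the first case not covered by Kohn's theorem. The reason is that these local questions contain the arithmetic of arbitrary polynomials.

\begin{theorem}\label{main}
Let $F$ be a polynomial on $\R^d$ with complex coefficients and degree at most $D$, where $D\ge1$. Put $n=3d+10$ and $N=12D+259$. There is a system of complex vector fields on $\R^n$, with polynomial coefficients and of step $\le3$ everywhere, with the following properties.
\begin{enumerate}
\item[(a)] For each $\mu\ge0$, it is subelliptic at the origin with gain $\frac1{N(1+\mu)}$ if and only if there is $c>0$ such that
\begin{equation}\label{poly}
|F(k)|\ge c\,(1+|k|)^{-\mu}\qquad\text{for all }k\in\Z^d .
\end{equation}
No gain larger than $1/N$ holds there.
\item[(b)] $\LL$ is hypoelliptic in some neighborhood of the origin if and only if for every $\delta>0$ there is $c_\delta>0$ such that
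\begin{equation}\label{expo}
|F(k)|\ge c_\delta\, e^{-\delta|k|}\qquad\text{for all }k\in\Z^d .
\end{equation}
\end{enumerate}
The fields depend affinely on $F$, and are defined over $\mathbb Q(i)$ if $F$ is.
\end{theorem}

Conditions of this type are familiar from the global theory of Greenfield and Wallach \cite{GW}. In its terms, the system is subelliptic at the origin exactly when $F(-i\nabla)$ is invertible on the smooth functions of the $d$-torus. It is hypoelliptic there exactly when $F(-i\nabla)$ is invertible on the real analytic ones.

\begin{corollary}\label{liouville}
There is a family of polynomial systems on $\R^{25}$, of step $\le3$ everywhere and depending affinely on $\alpha\in[1,2]$, such that at the origin:
\begin{enumerate}
\item[(a)] Subellipticity holds if and only if $\alpha$ is irrational and is not a Liouville number. The supremum of the gains is then $1/(283\,\mu(\alpha))$, where $\mu(\alpha)$ is the irrationality exponent of $\alpha$.
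\item[(b)] Hypoellipticity holds if and only if $\inf_{j\ge1}e^{\delta j}\dist(j\alpha,\Z)>0$ for every $\delta>0$.
\end{enumerate}
\end{corollary}

Thus almost every member of the family is subelliptic, while a residual set of members are not even hypoelliptic. A dense set of members are hypoelliptic without being subelliptic. Every number in $(0,\frac1{566}]$ is the supremum of the gains for some $\alpha$.

Removing irrational coefficients does not improve matters. Call a system \emph{rational} if its coefficients are polynomials over $\mathbb Q(i)$ and its step is $\le3$ everywhere.

\begin{theorem}\label{logic}\
\begin{enumerate}
\item[(a)] No algorithm decides whether a rational system on $\R^{43}$ is subelliptic at the origin. None decides whether its sum of squares is hypoelliptic near the origin.
\item[(b)] For some $n$, the set of rational systems on $\R^n$ which are subelliptic at the origin is $\Sigma^0_2$-complete. In particular, neither this set nor its complement is recursively enumerable.
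\item[(c)] There is a rational system whose largest gain at the origin is a noncomputable, hence transcendental, number.
\end{enumerate}
\end{theorem}

The consequences for criteria and for multiplier algorithms are discussed in \S\ref{criteria}.

All these results come from one construction, which we now describe. Let $\Phi(k,\beta)$ be a polynomial map from $\R^d\times\R$ to a finite-dimensional complex vector space, of degree at most $D$. Put
\[
N=12D+259,\qquad M=(N-1)/2,\qquad A=D+3 .
\]
Note that $M$ is odd. On $\R^{3d+10}$ use the coordinates
\[
s,\ t,\ w,\ v,\ x,\ y\in\R,\qquad z_0,\dots,z_d\in\R^2,\qquad P=(h,b,p_1,\dots,p_d)\in\R^{d+2}.
\]
Write $z^\perp=(-z'',z')$ for $z=(z',z'')$, and abbreviate
\begin{gather*}
T=-i\p_t,\qquad K=h^NT,\qquad q_0=1,\qquad q_j=p_j/h^2\quad(1\le j\le d),\\
\beta=b/h^2,\qquad \gamma=\tfrac32+\tfrac14\beta^2,\qquad r=h^A,\qquad R=h^4,\\
m=x^2+R^4,\qquad S=ym^3-R^{14},\qquad S_j=|z_j|^2-r^2 .
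\end{gather*}
The fields are the following; a vector-valued expression stands for the list of its components.
\begin{align*}
&\text{(I)} && \p_s;\\
&\text{(II)} && \p_w+wT,\qquad w^2T,\qquad w\nabla_P;\\
&\text{(III)} && \p_v+(h^Mv-v^3)T;\\
&\text{(IV$_j$)} && \nabla_{z_j}+S_j(\nabla_{z_j}S_j)T-iq_jr^{-2}z_j^\perp K,\qquad r^{-3}S_jK\qquad(0\le j\le d);\\
&\text{(V)} && \p_x+S(\p_xS)T-\gamma R^{-14}xym^2K,\qquad \p_y+S(\p_yS)T,\\
& && R^{-15}SK,\qquad (R^{-3}x^2+iR^{-5}x^4)K;\\
&\text{(VI)} && K,\qquad qK,\qquad h^{-1}\Phi(q,\beta)K,\qquad\text{where }q=(q_1,\dots,q_d).
\end{align*}
The factor $h^N$ in $K$ cancels all negative powers of $h$, so the coefficients are polynomials. With $W=\p_w+wT$ we have $[W,w\nabla_P]=\nabla_P$ and $[W,[W,w^2T]]=2T$. Every other coordinate derivative appears in the list modulo a multiple of $T$. So the step is $\le3$ everywhere.

For $\lambda\ge1$ define
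\begin{equation}\label{Omega}
\Omega(\lambda)=\min\big\{|k|+\lambda^{\beta^2}+\lambda|\Phi(k,\beta)|\ :\ k\in\Z^d,\ |\beta|\le1\big\}.
\end{equation}
Then $1\le\Omega(\lambda)\le C\lambda$. The results above will be read off from the following statement.

\begin{proposition}\label{precise}\
\begin{enumerate}
\item[(a)] The system {\rm(I)--(VI)} is subelliptic with gain $\eps$ at the origin if and only if $\Omega(\lambda)\ge c\lambda^{N\eps}$ for some $c>0$ and all $\lambda\ge1$.
\item[(b)] If $\Omega(\lambda)/\log\lambda\to\infty$ as $\lambda\to\infty$, then $\LL$ is hypoelliptic in $\R^{3d+10}$. Otherwise it is hypoelliptic in no neighborhood of the origin.
\end{enumerate}
\end{proposition}

The mechanism is as follows. At frequency $\tau$ in the variable $t$, the field $K$ becomes the number $\kappa=\tau h^N$, and $P$ behaves as a parameter. Group (IV$_j$) is a magnetic form confined to a circle of radius $r$. Its energy is small only if the flux $\kappa q_j$ is nearly an integer, and the smallness of $r$ magnifies any discrepancy into a power of $\tau$. For $j=0$ this makes $\kappa$ nearly an integer, and (III) excludes $\kappa=0$.

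The main obstacle is to distinguish $\kappa=1$ from $\kappa=2,3,\dots$. Vector fields have no terms of order zero, so a power of an approximate solution is again an approximate solution, at a multiple of the frequency. Group (V) makes the distinction by means of the $L^2$ norm. Its approximate solutions are spread along a curve with density $m^{\kappa\gamma-3}$, which for $|\beta|\le1$ is integrable if $\kappa=1$ and is not if $\kappa\ge2$. Once $\kappa=1$, the point $q$ is nearly integral, and (VI) evaluates $\Phi$ there.

Several ingredients are borrowed. Groups (I) and (II) are a variant of Christ's example \cite{Ch}. Confinement by wells such as (III) is standard for Witten Laplacians \cite{HN}. The quantization of flux is the Aharonov--Bohm effect, which Christ and Fu \cite{CF} applied to compactness in the $\bar\partial$-Neumann problem. That $L^2$ and $L^\infty$ estimates for complex fields can behave differently was discovered by Journ\'e and Tr\'epreau \cite{JT}. The role of the logarithm in part (b) goes back to Morimoto \cite{Mo}. Small divisors are known to occur in a different local problem, that of solvability for operators with indefinite symbols on nilpotent groups \cite{MR}.

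\section{Spectral analysis of three model problems}

Below, $X\lesssim Y$ means $X\le CY$ with $C$ independent of the frequency, the parameters $P$ and the function being estimated. Fix $\chi\in C_0^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. For real $\varphi$ and $g\in C_0^\infty(\R)$,
\begin{equation}\label{ibp}
\|g'+\varphi g\|^2=\|g'\|^2+\|\varphi g\|^2-\int\varphi'|g|^2 .
\end{equation}
In particular, for real $\eta$,
\begin{equation}\label{unc}
|\eta|\,\|g\|^2\le\|g'\|^2+\eta^2\|xg\|^2 .
\end{equation}

We begin with an inequality of Hardy type. For $0<R\le1$, $m=x^2+R^4$ and $a\in\R$, let
\[
H_a(G)=\int_\R\Big|G'+\frac{ax}{m}G\Big|^2+Y|G|^2\,dx,\qquad Y=R^{-6}x^4+R^{-10}x^8 .
\]

\begin{lemma}\label{hardy}
Let $1\le a_0\le2$. With absolute constants:
\begin{enumerate}
\item[(a)] $H_a(G)\gtrsim R^{2a_0-3}\|G\|^2$ for all $a\le a_0$ and all $G\in C_0^\infty(\R)$.
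\item[(b)] $H_{a_0}(G)\lesssim R^{2a_0-3}\|G\|^2$ for $G=m^{-a_0/2}\chi(x/R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu=R^{2a_0-3}/64$ and $\psi(x)=\mu\, m^{a_0}\int_0^x m^{-a_0}$. Then $x\psi\ge0$ and $\psi'=\mu+2a_0x\psi/m$. Expanding $\|G'+axG/m+\psi G\|^2\ge0$ and integrating by parts gives
\[
\Big\|G'+\frac{ax}{m}G\Big\|^2\ge\int\Big(\psi'-\frac{2ax\psi}{m}-\psi^2\Big)|G|^2\ge\int(\mu-\psi^2)|G|^2 .
\]
Since $\int_0^\infty m^{-a_0}\le2R^{2-4a_0}$, we have $|\psi|\le\frac1{32}R^{-1}(m/R^2)^{a_0}$. Hence
\[
\psi^2\le\tfrac1{128}R^{-2}\big(|x/R|^{4a_0}+R^{4a_0}\big)\le Y+\mu/2 ,
\]
which proves (a).

In (b), the interval $|x|\le R^2/2$ shows that $\|G\|^2\gtrsim R^{2-4a_0}$. Moreover $G'+a_0xG/m=R^{-1}m^{-a_0/2}\chi'(x/R)$, so both terms of $H_{a_0}(G)$ are $O(R^{-1-2a_0})$.
\end{proof}

Now replace $T$ by a number $\tau>0$, so that $K$ becomes $\kappa=\tau h^N$, and fix $P$. The groups (III), (IV$_j$) and (V) then act on functions of $v$, of $z_j$, and of $(x,y)$ respectively. Denote the corresponding sums of squared norms by $Q^{\rm III}$, $Q^{\rm IV}_j$ and $Q^{\rm V}$.

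\begin{lemma}\label{models}
The following hold for all test functions $g$ of the appropriate variables.
\begin{enumerate}
\item[(a)] If $h\le0$ or $\kappa\le h$, then $Q^{\rm III}(g)\ge\frac12\tau^{1/2}\|g\|^2$.
\item[(b)] If $h>0$, then
\[
Q_j^{\rm IV}(g)\ge\Big(\frac{\dist(\kappa q_j,\Z)}{(2+|q_j|)\,r}\Big)^2\|g\|^2 .
\]
\item[(c)] If $R\le\frac1{64}$ and $\kappa\ge\frac56$, then $Q^{\rm V}(g)\gtrsim R^{-2\vartheta}\|g\|^2$, where
\[
\vartheta=\min\big(\kappa\gamma-\tfrac32,\ \tfrac12\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{ibp} and \eqref{unc},
\[
Q^{\rm III}(g)\ge\|g'\|^2+3\tau\|vg\|^2-\tau h^M\|g\|^2\ge\big((3\tau)^{1/2}-\tau h^M\big)\|g\|^2 .
\]
If $h\le0$ then $h^M\le0$. If $h>0$ and $\kappa\le h$, then $\tau h^{2M}\le1$, so $\tau h^M\le\tau^{1/2}$.

(b) Drop the index $j$, and write $|z|^2=r^2(1+\zeta)$. Let $\theta$ be the polar angle. The scalar product of $z^\perp$ with the first expression in (IV) is $\p_\theta-i\kappa q(1+\zeta)$. The last field in (IV) is multiplication by $\kappa\zeta/r$. Expansion in Fourier series in $\theta$ gives $Q^{\rm IV}(g)\ge\int E^2|g|^2$, where
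\[
E^2=\frac{\dist(\kappa q(1+\zeta),\Z)^2}{r^2(1+\zeta)}+\frac{\kappa^2\zeta^2}{r^2}.
\]
If $|\zeta|\ge1$, then $\dist(\kappa q,\Z)\le\kappa|q|\le|q|rE$. If $|\zeta|<1$, then
\[
\dist(\kappa q,\Z)\le\dist(\kappa q(1+\zeta),\Z)+\kappa|q\zeta|\le(\sqrt2+|q|)\,rE .
\]

(c) Note that $-\frac14\le\vartheta\le\frac12$. Use coordinates $(x,\zeta)$, where $\zeta=R^{-14}S$, so that $y=R^{14}(1+\zeta)m^{-3}$. Write $g=m^{3/2}G(x,\zeta)$. Then $|g|^2dx\,dy=R^{14}|G|^2dx\,d\zeta$, and it suffices to obtain the lower bound for each fixed $\zeta$.

If $|\zeta|>R^{1/2}$, the third field in (V), which is multiplication by $\kappa\zeta/R$, gives the lower bound $cR^{-1}\ge cR^{-2\vartheta}$.

Let $|\zeta|\le R^{1/2}$, and call the first two fields $Z_x$, $Z_y$. Since $\p_xS=(6xy/m)\p_yS$,
\[
\Big(Z_x-\frac{6xy}{m}Z_y\Big)g=m^{3/2}\Big(\p_xG+\frac{ax}{m}G\Big),\qquad a=3-\kappa\gamma(1+\zeta).
\]
Here $|6xy/m|\le6$, because $|x|/m\le\frac12R^{-2}$ and $|y|\le2R^2$. Together with the fourth field, $Z_x$ and $Z_y$ therefore control $H_a(G(\cdot,\zeta))$. Moreover
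\[
a\le3-(\tfrac32+\vartheta)(1-R^{1/2})\le a_0:=\tfrac32-\vartheta+2R^{1/2},
\]
and $1\le a_0\le2$. Lemma~\ref{hardy}(a) gives the lower bound $cR^{-2\vartheta+4\sqrt R}\ge c'R^{-2\vartheta}$.
\end{proof}

\section{The bottom of the spectrum}

Let $X$ denote all the coordinates other than $s$ and $t$. For $\tau\in\R$ and a test function $f(X)$, let $Q_\tau(f)$ be the sum of $\|Zf\|^2$ over the fields (II)--(VI), with $T$ replaced by $\tau$.

\begin{proposition}\label{bottom}
Let $|\tau|$ be sufficiently large, and put $\lambda=|\tau|^{1/N}$. Then
\begin{equation}\label{lower}
Q_\tau(f)\gtrsim\Omega(\lambda)^2\|f\|^2\qquad\text{for all }f\in C_0^\infty .
\end{equation}
If $\tau>0$, there is $f_\tau\in C_0^\infty$, supported where $|X|\lesssim\lambda^{-1}$, such that
\begin{equation}\label{upper}
\|f_\tau\|=1,\qquad Q_\tau(f_\tau)\lesssim\Omega(\lambda)^2 .
\end{equation}
\end{proposition}

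\begin{proof}[Proof of \eqref{lower}]
If $\tau<0$, then \eqref{ibp} gives $\|(\p_w+\tau w)f\|^2\ge|\tau|\|f\|^2$, which suffices.

Let $\tau>0$. The fields (III)--(VI) do not differentiate in $P$ or $w$. Fix $P$, and let $e^2$ be the infimum of their form over test functions of $(v,z_0,\dots,z_d,x,y)$ of norm one. It is enough to show that $e\gtrsim\Omega(\lambda)$, uniformly in $P$. Each lower bound in Lemma~\ref{models} applies to $e^2$, and so does the squared modulus of each multiplier in (VI). Since $\Omega(\lambda)\lesssim\lambda$, we may assume that $e\le\delta\lambda$ for a small constant $\delta\le1$. The constants below do not depend on $\delta$.

\emph{Step 1: $\kappa$ is close to $1$.} By Lemma~\ref{models}(a), $h>0$ and $\kappa>h$. By (VI), $(\lambda h)^N=\kappa\le e\le\lambda$. Hence $h\le\lambda^{-1/2}$, and $e\le\lambda\le h^{-2}$. Lemma~\ref{models}(b) with $j=0$ gives
\[
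\dist(\kappa,\Z)\le3eh^A\le3h^2<h .
\]
As $\kappa>h$, the integer nearest to $\kappa$ is positive. So $\kappa\ge1-h$, and Lemma~\ref{models}(c) gives
\begin{equation}\label{etheta}
e\gtrsim h^{-4\vartheta}.
\end{equation}
If $\kappa\ge\frac32$, then $\vartheta=\frac12$ and $e\gtrsim h^{-2}\ge\lambda$, which is impossible for small $\delta$. Thus the nearest integer is $1$. Since $\kappa=(\lambda h)^N$, we conclude that
\[
\tfrac12\le\lambda h\le2,\qquad|\kappa-1|\lesssim\lambda^{1-A}.
\]

\emph{Step 2: the size of $\beta$.} We now have $4\vartheta\ge\min(\beta^2,1)-C\lambda^{-1}$. So \eqref{etheta} gives $e\gtrsim\lambda^{\min(\beta^2,1)}$. For small $\delta$ this forces $|\beta|\le1$, and
\[
e\gtrsim\lambda^{\beta^2}\ge1 .
\]

\emph{Step 3: $q$ is close to a lattice point.} By (VI), $|q|\le2e\le2\lambda$. Let $k\in\Z^d$ be nearest to $\kappa q$. Then $|k|\lesssim e$. Lemma~\ref{models}(b) and Step 1 give
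\[
|q-k|\le|\kappa q-k|+|\kappa-1||q|\lesssim\lambda^{2-A}.
\]
Consequently $|\Phi(k,\beta)-\Phi(q,\beta)|\lesssim\lambda^{D-1}\lambda^{2-A}=\lambda^{-2}$. By (VI) again, $\lambda|\Phi(q,\beta)|\lesssim e$, and so $\lambda|\Phi(k,\beta)|\lesssim e$.

All three terms in \eqref{Omega} are thus $O(e)$ at the admissible point $(k,\beta)$.
\end{proof}

\begin{proof}[Proof of \eqref{upper}]
Write $\Omega=\Omega(\lambda)$. Let $(k,\beta_0)$ realize the minimum in \eqref{Omega}, so that $|k|\lesssim\lambda$, and put $k_0=1$. Let $B$ be the cube of half-side $\tau^{-1/2}$ centered at
\[
P^0=(\lambda^{-1},\ \lambda^{-2}\beta_0,\ \lambda^{-2}k).
\]
For $P\in B$ and $0\le j\le d$,
\begin{equation}\label{close}
|\lambda h-1|+|\beta-\beta_0|+|q_j-k_j|+|\kappa q_j-k_j|\lesssim\lambda^2\tau^{-1/2}.
\end{equation}
The value of $N$ was chosen so that
\begin{equation}\label{room}
\tau^{-1/4}\le\lambda^{-64}\quad\text{and}\quad\tau^{-1/4}\le\lambda^{-3A-1}.
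\end{equation}
Define $\Gamma(\xi)=e^{-\tau\xi^2/2}\chi(\tau^{1/4}\xi)$. In $L^2(\R)$,
\begin{equation}\label{gauss}
\|\Gamma'+\tau\xi\Gamma\|+\tau\|\xi^2\Gamma\|+\tau^{1/2}\|\xi\Gamma\|+\tau^{-1/2}\|\Gamma'\|\lesssim\|\Gamma\| .
\end{equation}
For $P\in B$ let
\begin{align*}
g^{\rm III}(v)&=\exp\big(-\tau(\tfrac12h^Mv^2-\tfrac14v^4)\big)\,\chi(h^{-M/2}v),\\
g_j^{\rm IV}(z_j)&=\Gamma(S_j)\,e^{ik_j\theta_j},\\
g^{\rm V}(x,y)&=\Gamma(S)\,m^{\gamma/2}\chi(x/R),
\end{align*}
where $\theta_j$ is the polar angle of $z_j$. By \eqref{room}, $|S_j|\ll r^2$ and $|S|\ll R^{14}$ on the supports. These are therefore test functions, supported within $O(\lambda^{-1})$ of the origin and smooth in $P$. We claim that each of them, with its own form $Q^\bullet$, satisfies
\begin{equation}\label{each}
Q^\bullet(g)\lesssim\Omega^2\|g\|^2,\qquad\|\nabla_Pg\|\lesssim\tau^{1/2}\|g\| .
\end{equation}

\emph{The factor $g^{\rm III}$.} With $v=h^{M/2}\xi$, the exponent is $-(\kappa/h)(\frac12\xi^2-\frac14\xi^4)$, and $\kappa/h$ is comparable to $\lambda$. So $\|g\|^2\gtrsim h^{M/2}\lambda^{-1/2}$, while the exponential is $O(e^{-c\lambda})$ on the support of $\chi'(\xi)$. The field (III) annihilates the exponential, which gives the first bound. Differentiating the exponential in $h$ produces a factor $O(\tau h^{2M-1})=O(\lambda^2)$, which gives the second.

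\emph{The factor $g_j^{\rm IV}$.} Here $dz_j=\frac12dS_j\,d\theta_j$. The first expression in (IV$_j$), applied to $g$, equals
\[
(\nabla S_j)\big(\Gamma'+\tau S_j\Gamma\big)e^{ik_j\theta_j}+\frac{iz_j^\perp}{|z_j|^2}\Big(k_j-\kappa q_j\big(1+r^{-2}S_j\big)\Big)g .
\]
The first term is handled by \eqref{gauss}. By \eqref{close}, the coefficient of $g$ in the second is $O(\lambda^{3A+1}\tau^{-1/4})=O(1)$ on the support. The same bound holds for $\kappa r^{-3}S_j$. Since $\p_hS_j$ is bounded, \eqref{gauss} also gives the bound for $\nabla_Pg$.

\emph{The factor $g^{\rm V}$.} Put $a_0=3-\gamma=\frac32-\frac14\beta^2\in[1,2]$. Then $g=\Gamma(S)m^{3/2}G(x)$, with $G$ as in Lemma~\ref{hardy}(b), and $dx\,dy=m^{-3}dx\,dS$. With $a=3-\kappa\gamma(1+R^{-14}S)$,
\begin{align*}
Z_xg&=(\p_xS)(\Gamma'+\tau S\Gamma)m^{3/2}G+\Gamma m^{3/2}\big(G'+axG/m\big),\\
Z_yg&=(\p_yS)(\Gamma'+\tau S\Gamma)m^{3/2}G .
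\end{align*}
On the support, the first derivatives of $S$ in $x,y,h$ are bounded, and
\[
|a-a_0|\,|x|/m+\kappa R^{-15}|S|\lesssim R^{-16}\tau^{-1/4}\lesssim1
\]
by \eqref{close} and \eqref{room}. So \eqref{gauss} and Lemma~\ref{hardy}(b) give
\[
Q^{\rm V}(g)\lesssim(1+R^{2a_0-3})\|g\|^2=(1+h^{-2\beta^2})\|g\|^2\lesssim\lambda^{2\beta_0^2}\|g\|^2\le\Omega^2\|g\|^2 .
\]
In $\nabla_Pg$, differentiation of $\Gamma(S)$ costs $O(\tau^{1/2})$, by \eqref{gauss}. Differentiation of $m^{\gamma/2}$ costs $O(\lambda^2\log\lambda)$. Differentiation of $\chi(x/R)$ costs $O(\lambda)$, because the norm of $m^{-a_0/2}$ on $R/2\le|x|\le R$ is $O(\|G\|)$. This proves \eqref{each}.

Let $\Psi_P$ be the product of $g^{\rm III}$, all the $g_j^{\rm IV}$, and $g^{\rm V}$, divided by its norm. Then $\|\nabla_P\Psi_P\|\lesssim\tau^{1/2}$ by \eqref{each}. Put
\[
f=\Gamma(w)\,\rho(P)\,\Psi_P,\qquad\rho(P)=\prod_l\chi\big(\tau^{1/2}(P_l-P_l^0)\big).
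\]
The groups (III)--(V) contribute $O(\Omega^2\|f\|^2)$ to $Q_\tau(f)$, by \eqref{each}. By \eqref{close}, the multipliers in (VI) are
\[
O\big(1+|k|+\lambda|\Phi(k,\beta_0)|+\lambda^{D+2}\tau^{-1/2}\big)=O(\Omega)
\]
on $B$. The first two fields in (II) contribute $O(\|f\|^2)$, by \eqref{gauss}. Finally,
\[
\|w\nabla_Pf\|\lesssim\tau^{-1/2}\|\Gamma\|\big(\|\nabla\rho\|+\tau^{1/2}\|\rho\|\big)\lesssim\|\Gamma\|\,\|\rho\|=\|f\| .
\]
Take $f_\tau=f/\|f\|$.
\end{proof}

\section{Conclusion of the proofs}

Write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and $\ell(\xi)=\log(e+|\xi|)$, and let $\Lambda$ be the Fourier multiplier with symbol $\ell$. For real fields the next lemma is due to Morimoto \cite{Mo}. We give the proof by operators of variable order, as in \cite{Ch01}, to make clear that no control of $Z_j^*u$ is needed.

\begin{lemma}\label{superlog}
Let $Z_j$ be smooth complex vector fields on $\R^n$. Suppose that for every bounded open set $V$ and every $\delta>0$ there is $C$ such that
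\begin{equation}\label{sl}
\|\Lambda u\|^2\le\delta Q(u)+C\|u\|^2\qquad\text{for all }u\in C_0^\infty(V).
\end{equation}
Then $\LL$ is hypoelliptic in $\R^n$.
\end{lemma}

\begin{proof}
In this proof $x$ denotes a point of $\R^n$. Let $\LL u$ be smooth near $x_0$. After cutting off $u$, we may assume that $u\in H^{-\nu}$ for some $\nu>0$, that $u$ has compact support in a ball $V$, and that $\LL u$ is smooth in a neighborhood $U\subset V$ of $x_0$. We also cut off the coefficients outside $V$.

Choose $\varphi\in C_0^\infty(U)$ with $0\le\varphi\le1$ and $\varphi=1$ near $x_0$. Given $\nu'>0$, put $J=\nu+\nu'+2$. For $0<\eps\le1$ let $\mathcal A$ be the operator with symbol
\[
a(x,\xi)=\langle\xi\rangle^{J\varphi(x)-\nu-2}\langle\eps\xi\rangle^{-J}.
\]
Then $g=\mathcal Au$ belongs to $H^2$. All bounds from here on are uniform in $\eps$.

We have $|\p_x^i\p_\xi^ja|\lesssim a\,\ell^{|i|}\langle\xi\rangle^{-|j|}$ for all multi-indices $i,j$. Thus $a$ is bounded in $S^{\nu'}_{1,1/4}$, and has order $-\nu-2$ off $\supp\varphi$. By pseudolocality, $\mathcal A\LL u$ is bounded in $L^2$. Likewise $(1-\theta)g$ is bounded in $H^2$, if $\theta\in C_0^\infty(V)$ equals $1$ near $\supp u$.

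Let $Y$ be one of the $Z_j$ or $Z_j^*$. Each term in the expansion of the symbol of $[\mathcal A,Y]$ is $a$ times a symbol whose derivatives are $O(\ell^{1+|i|}\langle\xi\rangle^{-|j|})$. Divide by $a$ and correct the resulting error repeatedly; each correction gains a factor $\ell/\langle\xi\rangle$. After finitely many steps we obtain
\[
\mathcal AY=(Y+B_Y)\mathcal A+E_Y .
\]
Here $E_Y$ has order $-\nu-2$, and the symbol of $B_Y$ is $\ell$ times a bounded element of $S^0_{1,1/4}$. In particular $\|B_Yg\|+\|B_Y^*g\|\lesssim\|\Lambda g\|$. Applying this identity twice shows that
\[
\sum_j(Z_j^*+B_{Z_j^*})(Z_j+B_{Z_j})g
\]
is bounded in $L^2$. Pairing with $g$ gives $Q(g)\lesssim\|\Lambda g\|^2+1$.

Now apply \eqref{sl} to $\theta g$, with $\delta$ small. It follows that $\|\Lambda g\|^2\lesssim\|g\|^2+1$. Since $\ell(\xi)\to\infty$ and $g$ is bounded in $H^{-\nu-\nu'}$, we conclude that $g$ is bounded in $L^2$. Letting $\eps\to0$ shows that $u\in H^{\nu'}$ in a neighborhood of $x_0$ which does not depend on $\nu'$.
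\end{proof}

\begin{proof}[Proof of Proposition~\ref{precise}]
Let $(\sigma,\tau,\eta)$ be dual to $(s,t,X)$. If $f=f_{\sigma,\tau}$ is the normalized partial Fourier transform of $u$ in $(s,t)$, then
\[
Q(u)=\iint\big(\sigma^2\|f\|^2+Q_\tau(f)\big)\,d\sigma\,d\tau .
\]
We first control $\eta$. For $f$ supported in a fixed bounded set, and all $\tau\in\R$,
\begin{equation}\label{eta}
\int|\eta|\,|\hat f(\eta)|^2d\eta\lesssim Q_\tau(f)+\langle\tau\rangle\|f\|^2 .
\end{equation}
Indeed, let $X_l$ be a coordinate which is not a component of $P$. Then $\|\p_{X_l}f\|^2\lesssim Q_\tau(f)+\tau^2\|f\|^2$, and we use $|\eta_l|\le\langle\tau\rangle+\eta_l^2/\langle\tau\rangle$. If $X_l$ is a component of $P$, then \eqref{unc} and \eqref{ibp} give
\[
\int|\eta_l|\,|\hat f|^2\le\|\p_wf\|^2+\|w\p_{X_l}f\|^2\le Q_\tau(f)+|\tau|\,\|f\|^2 .
\]

(a) Suppose that $\Omega(\lambda)\gtrsim\lambda^{N\eps}$. Then $\eps\le1/N$, and \eqref{lower} gives $\langle\tau\rangle^{2\eps}\|f\|^2\lesssim Q_\tau(f)+\|f\|^2$ for all $\tau$. Since
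\[
\langle(\sigma,\tau,\eta)\rangle^{2\eps}\lesssim\sigma^2+\langle\tau\rangle^{2\eps}\big(1+|\eta|/\langle\tau\rangle\big),
\]
this and \eqref{eta} imply \eqref{sub} on every bounded set.

Conversely, test \eqref{sub} with $u=e^{i\tau t}\chi(t/\delta)\chi(s/\delta)f_\tau(X)$, where $\delta$ is small and fixed. For large $\tau$ we have $\|u\|_{H^\eps}\gtrsim\tau^\eps$, while $Q(u)+\|u\|^2\lesssim\Omega(\lambda)^2$ by \eqref{upper}. Hence $\Omega(\lambda)\gtrsim\lambda^{N\eps}$.

(b) Suppose that $\Omega(\lambda)/\log\lambda\to\infty$. By \eqref{lower}, for each $\delta>0$ we have $\ell(\tau)^2\|f\|^2\le\delta Q_\tau(f)+C_\delta\|f\|^2$. Also
\[
\ell(\sigma,\tau,\eta)^2\le C\ell(\tau)^2+\delta\sigma^2+\delta|\eta|/\langle\tau\rangle+C_\delta .
\]
With \eqref{eta} this yields \eqref{sl}, and Lemma~\ref{superlog} applies.

In the opposite case we use the variable $s$, as in \cite{Mo} and \cite{Ch}. Along a sequence $\tau\to+\infty$ we have $Q_\tau(f_\tau)\le E^2$ with $E=C\log\tau$. Let $\mathcal P_\tau\ge0$ be the selfadjoint operator associated with the closure of $Q_\tau$. Let $g$ be the spectral projection of $f_\tau$ onto $[0,2E^2]$. Then $\langle g,f_\tau\rangle=\|g\|^2\ge\frac12$. The function
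\[
u_\tau=e^{i\tau t}\cosh\big(s\,\mathcal P_\tau^{1/2}\big)g
\]
satisfies $\LL u_\tau=0$ in the sense of distributions. On any bounded open set $V'$ we have $\|u_\tau\|_{L^2(V')}\lesssim\tau^{C'}$ for some $C'$.

Suppose that $\LL$ is hypoelliptic in such a set $V'\ni0$, and let $0\in V\Subset V'$ be open. The solutions of $\LL u=0$ form a closed subspace of $L^2(V')$ consisting of smooth functions. By the closed graph theorem they satisfy $\sup_V|\p_t^ju|\le C_j\|u\|_{L^2(V')}$ for every $j$. Apply this to $u_\tau$ at $s=t=0$. For large $\tau$ it gives $|g|\lesssim\tau^{C'-j}$ on the support of $f_\tau$. When $j>C'$, this contradicts $\langle g,f_\tau\rangle\ge\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\Phi(k,\beta)=(F(k),\beta)$. Then
\[
\Omega(\lambda)=1+\min_{k\in\Z^d}\big(|k|+\lambda|F(k)|\big).
\]
If $F$ has a zero in $\Z^d$, then $\Omega$ is bounded and all the conditions in the theorem fail. Assume that it has none.

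If \eqref{poly} holds, then $\Omega(\lambda)\gtrsim\min_k\big(\langle k\rangle+\lambda\langle k\rangle^{-\mu}\big)\ge\lambda^{1/(1+\mu)}$. Conversely, assume $\Omega(\lambda)\gtrsim\lambda^{1/(1+\mu)}$. Given $k$ with $|F(k)|\le1$, take $\lambda=\langle k\rangle/|F(k)|$. Then $\Omega(\lambda)\le3\langle k\rangle$, and \eqref{poly} follows. Since also $\Omega(\lambda)\lesssim\lambda$, Proposition~\ref{precise}(a) gives (a).

Suppose that $\Omega(\lambda)\le C\log\lambda$ for arbitrarily large $\lambda$. The minimizers then satisfy $|k|\le C\log\lambda$ and $|F(k)|\le C\lambda^{-1}\log\lambda$, so \eqref{expo} fails for $\delta=1/(2C)$. Conversely, if \eqref{expo} fails for some $\delta$, then $|F(k)|\le e^{-\delta|k|}$ for infinitely many $k$. Taking $\lambda=e^{\delta|k|}$ gives $\Omega(\lambda)\le2+\delta^{-1}\log\lambda$. Proposition~\ref{precise}(b) now gives (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{liouville}]
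Take $d=5$, $D=2$ and $F(k)=\alpha j-k_5$, where $j=1+k_1^2+\dots+k_4^2$. By the four squares theorem, $j$ ranges over all positive integers. When $|F(k)|\le1$, the quantities $1+|k|$ and $j$ are comparable. So \eqref{poly} becomes $\dist(j\alpha,\Z)\gtrsim j^{-\mu}$, and \eqref{expo} becomes the condition in (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{logic}]
(a) Let $F$ have integer coefficients. If it has no zero in $\Z^d$, then \eqref{poly} holds with $\mu=0$, and the system of Theorem~\ref{main} is subelliptic and hypoelliptic. If it has a zero, the system is neither. No algorithm decides whether an integer polynomial in $11$ variables has a zero in $\Z^{11}$; this is Sun's form \cite{Sun} of the solution of Hilbert's tenth problem.

For (b) and (c) we use the Davis--Putnam--Robinson--Matiyasevich theorem in its universal form \cite{Mat}. There is an integer polynomial $\mathcal U(\iota,k_1,\dots,k_d)$ such that from an enumeration of any recursively enumerable set $\mathcal W$ of pairs of positive integers one can compute an integer $\iota$ with
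\[
\mathcal W=\{(k_1,k_2)\in\Z^2:\ \mathcal U(\iota,k)=0\text{ for some }k_3,\dots,k_d\in\Z\}.
\]
Suppose that $\mathcal W$ is nonempty and that $k_2/k_1\le\frac12$ on $\mathcal W$. Put
\[
\beta_*=\inf_{\mathcal W}k_2/k_1,\qquad\Phi(k,\beta)=\big(\mathcal U(\iota,k),\ k_1\beta-k_2\big).
\]
Each pair in $\mathcal W$ gives a bound $\Omega(\lambda)\le C+\lambda^{(k_2/k_1)^2}$, with $C$ depending on the pair.

We claim that also $\Omega(\lambda)\gtrsim\lambda^{\beta_*^2}$. We may assume that $\lambda>1$ and $\Omega(\lambda)\le\lambda^{1/4}$. A minimizer then has $|\Phi(k,\beta)|\le\lambda^{-3/4}<1$. So $\mathcal U(\iota,k)=0$ and $\beta\ge\beta_*-\lambda^{-3/4}$, whence $\lambda^{\beta^2}\gtrsim\lambda^{\beta_*^2}$, as claimed. By Proposition~\ref{precise}(a),
\begin{equation}\label{gain}
\text{the gain $\eps>0$ holds at the origin if and only if }\eps\le\beta_*^2/N .
\end{equation}

For (c), let the ratios $k_2/k_1$ form a computable decreasing sequence in $(0,\frac12]$ with noncomputable limit. An example is given by the partial sums of $\frac12-\sum_{j\in\mathcal H}4^{-j-1}$, in the order of an enumeration of a nonrecursive, recursively enumerable set $\mathcal H$ of nonnegative integers.

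For (b), given a recursively enumerable set $\mathcal E$ of positive integers, take $\mathcal W=\{(2,1)\}\cup\{(j+2,1):j\in\mathcal E\}$. By \eqref{gain}, the resulting system is subelliptic if and only if $\mathcal E$ is finite. Finiteness is $\Sigma_2^0$-complete \cite[Chapter IV]{So}.

It remains to check that subellipticity at the origin is itself a $\Sigma^0_2$ property. It asserts the existence of a positive integer $J$ such that \eqref{sub} holds with $\eps=1/J$, $C=J$ and $V$ the ball of radius $1/J$. By density in $H^1_0(V)$, it suffices to test the products of $(1-J^2|\cdot|^2)_+^2$ with polynomials over $\mathbb Q(i)$. Each test compares two computable numbers, so its failure can be detected in finite time.
\end{proof}

\section{On criteria for subellipticity}\label{criteria}

H\"ormander's condition has the following form: for some $j$, the $j$-jet of the coefficients at the point lies in a certain semialgebraic set. No condition of this form describes subellipticity for complex fields of step $3$. Nor does one describe hypoellipticity, or the failure of either property. Indeed, in the family of Corollary~\ref{liouville} the jets depend affinely on $\alpha$. A countable union of semialgebraic subsets of the line is either countable or contains an interval. But each of the four sets of values of $\alpha$ in question is uncountable and has dense complement.

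A multiplier algorithm is a criterion of a different kind. It derives estimates one after another, and stops if it arrives at \eqref{sub}. Any effective and correct procedure of this sort enumerates a set of subelliptic systems. By Theorem~\ref{logic}(b), it must therefore miss some subelliptic rational system, whatever its rules may be. In the same way, no effectively verifiable finite certificates can account for all failures of subellipticity. The definition \eqref{sub} is of type $\Sigma_2^0$, and no equivalent condition is logically simpler.

None of this is caused by the linear dependence of our fields. Introduce a new variable $\sigma_j$ for each $Z_j$, and replace $Z_j$ by the pair $Z_j+\p_{\sigma_j}$, $\p_{\sigma_j}$. The new fields are linearly independent over $\mathbb C$ at every point, and still have step $\le3$. Their form is comparable to $Q(u)+\|\nabla_\sigma u\|^2$, and their sum of squares agrees with $\LL$ on functions independent of $\sigma$. So Proposition~\ref{precise} holds for them as well.

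We have not tried to minimize the dimension or the number of fields, and the results say nothing about systems in very low dimensions. The construction also relies on the curvature of (IV) and (V), that is, on the failure of formal integrability. It leaves open whether subellipticity has an algebraic characterization for formally integrable real analytic systems, such as the tangential Cauchy--Riemann equations for functions.

\end{document}
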